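\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[equation]{Definition}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Zero-Free Disks and the Hopf Conjecture on Uniformly Pinched Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the Hopf conjecture on the sign of the Euler characteristic for closed manifolds with $\delta_0$-pinched negative sectional curvature, where $\delta_0<1$ does not depend on the dimension. Under this pinching, the Gauss--Bonnet integrand lies between those of the two comparison space forms, with equality only in constant curvature. The proof rests on a dimension-free nonvanishing theorem for exponentials of $4$-forms. As an application, we obtain sharp lower bounds for $L^2$-Betti numbers and for the growth of Betti numbers.
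\end{abstract}

\tableofcontents

\section{Introduction}

A conjecture going back to Hopf predicts that a closed manifold $M$ of dimension $n=2m$ and negative sectional curvature satisfies $(-1)^m\chi(M)>0$. In dimensions two and four, the Gauss--Bonnet integrand has the required sign at every point \cite{Chern}. Geroch \cite{Geroch} showed that this is no longer so in dimension six. Singer proposed to prove instead that the $L^2$-Betti numbers of $M$ vanish outside the middle degree. Gromov \cite{Gromov} carried out this program for K\"ahler manifolds, and a proof of Singer's conjecture for aspherical four-manifolds has recently been announced \cite{OpenAI}. For general negatively curved metrics and $n\geq 6$, both conjectures are open.

Two classical methods give the sign of $\chi(M)$ under a pinching hypothesis $-1\leq \sec_g\leq-\delta$. Bourguignon and Karcher \cite{BK} estimate the eigenvalues of the curvature operator. Donnelly and Xavier \cite{DX} prove an integral inequality for forms on the universal cover. Their estimate was refined by Jost and Xin \cite{JX} and by Ballmann and Br\"uning \cite{BB}, and Di Cerbo and Stern \cite{DS} developed it into Price inequalities which bound Betti numbers in terms of the injectivity radius. Both methods need $\delta=1-O(1/n)$ in order to determine the sign. For example, when $-(1+\epsilon)^2\leq\sec_g\leq-1$, the inequalities of \cite{DS} reach the degree $m-1$ only if $\epsilon\leq 1/(n-2)$.

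In this paper, we show that a single pinching constant suffices in all dimensions.

\begin{theorem}[See Theorem \ref{sharp}]\label{main}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $(M^n,g)$ be a closed Riemannian manifold of dimension $n=2m$. Assume
\[
-b\leq\sec_g\leq -a,\qquad a\geq\delta_0 b,
\]
where $a$ and $b$ are positive continuous functions on $M$. Then
\[
\frac{2}{\Vol(S^n)}\int_M a^m\,dv\;\leq\;(-1)^m\chi(M)\;\leq\;\frac{2}{\Vol(S^n)}\int_M b^m\,dv.
\]
Equality holds on the left only if $\sec_g\equiv-a$, and on the right only if $\sec_g\equiv-b$. In particular, $(-1)^m\chi(M)>0$.
\end{theorem}

In dimension four, the upper bound is due to Ville \cite{Ville}, who needs only $-b\leq\sec_g\leq0$. Our inequalities hold pointwise for the integrand, so by Geroch's example the method cannot dispense with pinching. The constant $\delta_0$ is effective but very close to $1$, and we have not computed it. We do not prove Singer's conjecture for these manifolds.

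The same technique applies to some metrics whose sectional curvature takes both signs. Let $I$ denote the curvature tensor of the unit sphere. For a $4$-tensor $E$, let $\|E\|$ be the largest operator norm of the linear maps obtained by dividing its four slots into two nonempty groups.

\begin{theorem}[See Theorem \ref{mixed}]\label{main2}
There is an absolute constant $c_0>0$ with the following property. Let $(M^n,g)$ be closed, with $n=2m$. Assume that at each point the curvature tensor can be written $R=\kappa(I+E)$, with $\kappa<0$ and
\[
\|\Ric_E\|\leq c_0n,\qquad (1+\max|\sec_E|)\,\|E\|\leq c_0n .
\]
Then $(-1)^m\chi(M)>0$.
\end{theorem}

For an Einstein metric one may take $\kappa E$ to be the Weyl tensor, and the first condition is then automatic. See \cite{HW} for earlier results under smallness assumptions on the Weyl tensor.

Price inequalities bound Betti numbers from above. Theorem \ref{main} supplies a lower bound in the degrees which they do not reach.

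\begin{corollary}[See Corollary \ref{betti}]\label{main3}
Let $(M^n,g)$ be closed and oriented, with $n=2m\geq4$, $\epsilon\geq0$, and $-\delta_0^{-1}\leq-(1+\epsilon)^2\leq\sec_g\leq-1$. Then
\[
\sum_k b_k^{(2)}(M)\geq \frac{2\Vol(M)}{\Vol(S^n)},
\]
where the sum runs over $k\equiv m \pmod 2$ with $|k-m|\leq\epsilon m+\frac12$.
\end{corollary}

Let us describe the proof. We show that the Gauss--Bonnet integrand of $I+zE$ has no complex zeros in a disk whose radius is independent of $n$. Barvinok's theorem on mixed discriminants \cite{Barvinok} suggested this formulation. The problem reduces to the convergence of the Feynman expansion of a fermionic Gaussian integral with a quartic interaction. The standard convergence theorems \cite{SW,FKT} use $L^1$--$L^\infty$ norms of the interaction, which here lose a power of $n$. A zero-free disk of constant radius is known for the related SYK model \cite{Zlokapa}, but there the interaction is random.

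A single graph without cut vertices can be estimated by ordering its vertices so that each has an earlier and a later neighbor, and reading the graph as a product of operators. Such orderings go back to \cite{LEC}, and this kind of estimate appears in \cite{MS}. There are, however, too many graphs to treat one at a time. Our main new ingredient is a random procedure which finds such an ordering while recording very little about the graph. All graphs with the same record are then summed at once, as a product of operators on an exterior algebra, and the cancellations among them are retained.

Finally, we note that in each even dimension $n\geq4$, Theorem \ref{main} applies to infinitely many manifolds which carry no hyperbolic metric \cite{GT}. Further examples are given in \cite{FJ} and \cite{Ontaneda}.

Throughout, $K$ denotes an absolute constant which may change from line to line.

\section{Some Operator Inequalities for Forms}\label{operators}

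In this section, we bound quartic operators on an exterior algebra linearly in the degree.

For a matrix, we write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. For a $4$-tensor $T$ on $\IC^N$, let $\|T\|$ be as in the introduction, let $\|T\|_2$ be the Hilbert--Schmidt norm, and let $|T|$ be the supremum of $|T(x,y,z,w)|$ over unit vectors. None of these norms increases if we permute the slots, or apply a matrix of norm at most one to a slot. Moreover,
\begin{align}\label{flat}
\|T\|\leq N|T|.
\end{align}
Indeed, $\sum_{j,k}\|T(x,e_j,e_k,\cdot)\|^2\leq N^2|T|^2$ for a unit vector $x$, and for matrices $A,B$ we have $|T(A,B)|\leq|T|\,\|A\|_1\|B\|_1\leq N|T|\,\|A\|_2\|B\|_2$.

Suppose $T'$ is obtained by contracting two slots of $T$ with two slots of $\overline T$. Then
\begin{align}\label{contract}
\|T'\|\leq\|T\|^2 .
\end{align}
To see this, divide the slots of $T'$ into inputs and outputs. We can order the two factors so that the first carries an input and the second an output. Regard the contracted slots as outputs of the first factor and inputs of the second. Then $T'$ is a composition of two maps of norm at most $\|T\|$.

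Let $a_i^*$ be exterior multiplication by $e_i$ on $\Lambda\IC^N$, and let $a_i$ be its adjoint. A monomial is \emph{normally ordered} if all factors $a^*$ stand to the left of all factors $a$. The next lemma uses the cancellation of the top order terms in the anticommutator of two cubic operators. This device is due to Bell \cite{Bell}; see also \cite{CHN,Christiansen}.

\begin{lemma}\label{cubic}
Let $\tau_i=\sum_{j,p,q}T_{ijpq}a_j^*a_pa_q$. Then on $\Lambda^k\IC^N$,
\[
\sum_i(\tau_i^*\tau_i+\tau_i\tau_i^*)\leq 32k\|T\|^2 .
\]
\end{lemma}

\begin{proof}
Set $Q(T)=\sum_ia_i^*\tau_i$. Let $\mu\geq0$ be the least constant such that $\|Q(T)\|\leq\mu k\|T\|$ on $\Lambda^k\IC^N$ for all $T$. Put $\sum_i(\tau_i^*\tau_i+\tau_i\tau_i^*)$ in normal order. The two terms of order six cancel. There remain five terms $\pm Q(T')$, with $T'$ as in \eqref{contract}, and two terms $\pm\sum B_{pq}a_p^*a_q$, where $B$ is a triple contraction of $T$ with $\overline T$. Since $\|B\|\leq\|T\|^2$, we obtain
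\[
\sum_i(\tau_i^*\tau_i+\tau_i\tau_i^*)\leq(5\mu+2)k\|T\|^2 .
\]
For unit vectors $u,w\in\Lambda^k\IC^N$, this gives
\[
|\langle Q(T)u,w\rangle|^2\leq\sum_i\|a_iw\|^2\sum_i\|\tau_iu\|^2\leq(5\mu+2)k^2\|T\|^2 .
\]
Hence $\mu^2\leq5\mu+2$, and so $\mu\leq6$.
\end{proof}

Now take finitely many copies of $\IC^N$, indexed by labels $c$. Let $a^*_{c,i}$ and $a_{c,i}$ be the corresponding operators on the exterior algebra of their direct sum. Given integers $k_c\geq1$, let $\Pi$ be the orthogonal projection onto the forms which have degree at most $k_c$ in the copy $c$, for every $c$. Fix a matrix $C$ with $\|C\|\leq1$. We call
\[
\phi_i=a^*_{c,i}\qquad\text{and}\qquad\phi_i=\sum_jC_{ij}a_{c,j}
\]
the \emph{outgoing} and the \emph{incoming} field with label $c$. Colons denote reordering into normal order, with the sign of the permutation.

\begin{corollary}\label{vertex}
Let $\phi^1,\dots,\phi^4$ be fields with labels $c_1,\dots,c_4$, not necessarily distinct. Assume that $\phi^2,\phi^3,\phi^4$ include an incoming and an outgoing field. Then $W=\sum T_{ijpq}:\!\phi^1_i\phi^2_j\phi^3_p\phi^4_q\!:$ satisfies
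\[
\|\Pi W\Pi\|\leq6\|T\|\sum_{r=2}^4\sqrt{k_{c_1}k_{c_r}} .
\]
\end{corollary}

\begin{proof}
Absorb the matrices $C$ into $T$. Then $W=\sum_ia^*_{c_1,i}\tau_i$ or $W=\sum_i\tau_ia_{c_1,i}$, where either the $\tau_i$ or their adjoints have the form of Lemma \ref{cubic}. The operator $\sum_i(\tau_i^*\tau_i+\tau_i\tau_i^*)$ is even and involves only the copies $c_2,c_3,c_4$. By the lemma, it is at most $32(k_{c_2}+k_{c_3}+k_{c_4})\|T\|^2$ on the range of $\Pi$. On the same space $\sum_ia^*_{c_1,i}a_{c_1,i}\leq k_{c_1}$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Ordering the Vertices of a Graph}\label{ordering}

This section is purely combinatorial. Consider $v$ \emph{internal} vertices $1,\dots,v$, each with four ordered legs, and two \emph{terminals} $s,t$, each with one leg. A \emph{graph of order $v$} is a perfect matching $H$ of these $4v+2$ legs. A \emph{tadpole} at a vertex $x$ is either a loop at $x$, or a component of $H\smallsetminus x$ which contains no terminal. A graph is \emph{reduced} if it has no tadpoles. Since $s$ and $t$ are the only vertices of odd degree, a reduced graph is connected.

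Fix a reduced graph $H$ of order $v\geq1$. The \emph{depth} of a vertex is
\[
d(x)=1+\operatorname{dist}(x,\{s,t\})\leq v+1 .
\]
The \emph{parent leg} of an internal vertex is its first leg leading to a vertex of smaller depth. That vertex is its \emph{parent}.

We sort the vertices by moving them through a ternary tree. The \emph{nodes} of this tree are the finite words $\nu$ in the ordered alphabet $-<0<+$. Each node has a \emph{level}, defined by
\[
\ell(\emptyset)=\ell(\nu-)=\ell(\nu+)=v+3,\qquad \ell(\nu0)=\ell(\nu)-1 .
\]
At any time a vertex is \emph{dormant} or \emph{live}, and a live vertex has a sign $\sigma(x)\in\{-,+\}$. All vertices start at the root. The terminals are live from the start, with $\sigma(s)=-$ and $\sigma(t)=+$, and we regard them as activated at the root. The internal vertices start dormant. A vertex which arrives alone at a node stops there. At a node $\nu$ which receives at least two vertices, we perform two steps.

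\begin{itemize}
\item[] \textbf{Motion.} A live vertex $x$ is sent to $\nu0$ if $d(x)<\ell(\nu)$, and to $\nu\sigma(x)$ if $d(x)>\ell(\nu)$. If $d(x)=\ell(\nu)$, it chooses between these two nodes by tossing an independent fair coin. A dormant vertex is sent to the same node as its parent. An edge is \emph{cut} at $\nu$ if its ends are sent from $\nu$ to different nodes.

\item[] \textbf{Activation.} Examine the dormant vertices $x$ at $\nu$ with $d(x)\geq\ell(\nu)-1$, in order of decreasing depth. A leg of $x$ is a \emph{witness} if its edge is cut at $\nu$, or if it leads to a deeper vertex which is now live. If $x$ has a witness, it becomes live. Let $y$ be the other end of its first witness. If that edge is cut, set $\sigma(x)=+$ when $y$ is sent to a later node than $x$, and $\sigma(x)=-$ otherwise. If it is not cut, set $\sigma(x)=\sigma(y)$.
\end{itemize}

Write $\alpha(x)$ for the node at which $x$ is activated. At the end, we order the vertices lexicographically by the nodes at which they stop. A leg is \emph{outgoing} if it leads to a later vertex, and \emph{incoming} otherwise. We call a node \emph{relevant} to $x$ if its level is at most $d(x)+2$.

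\begin{lemma}\label{procedure}
The procedure is well defined and has the following properties.
\begin{enumerate}
\item[(i)] If a vertex arrives dormant at $\nu$, then all its neighbors arrive at $\nu$.
\item[(ii)] Suppose $x$ arrives dormant at $\nu$, and a deeper neighbor of $x$ is activated at $\nu$. Then $\alpha(x)$ is $\nu$ or $\nu0$.
\item[(iii)] A node which receives at least two vertices receives at least two live vertices. The procedure stops almost surely.
\item[(iv)] The parent leg and the first witness of an internal vertex have opposite directions.
\item[(v)] From $\alpha(x)$ onward, $x$ reaches at most $5(j+1)$ relevant nodes having made at most $j$ tosses.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume (i) at $\nu$, so that the motion at $\nu$ is defined by induction on depth. Every vertex sent to $\nu\pm$ has depth at least $\ell(\nu)$. Both ends of a cut edge therefore have depth at least $\ell(\nu)-1$, and are live when they leave $\nu$. This proves (i) at the successors of $\nu$.

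(ii) We have $d(x)\geq\ell(\nu)-2$. If the inequality is strict, $x$ is activated at $\nu$. Otherwise it is sent to $\nu0$ and is activated there.

(iii) Suppose some vertex arrives dormant. Following parents, we find a live vertex $y$ at the same node. If $y$ were the only one, then by (i) the dormant vertices would form a union of tadpoles at $y$. Next, a live vertex tosses at bounded intervals, and each toss separates it from any given live companion with probability at least $\frac12$. So almost surely no two live vertices stay together forever.

(iv) Suppose that $y$ arrives live at $\nu$, and that an edge from $y$ to a shallower vertex $x$ is cut at $\nu$. Then $y$ is sent to $\nu\sigma(y)$. This is clear if $x$ is sent to $\nu0$, and otherwise $d(y)>d(x)\geq\ell(\nu)$. Hence $y$ ends on the side $\sigma(y)$ of $x$.

Now let $x$ be internal. Its parent edge is cut after $\alpha(x)$, so its parent ends on the side $-\sigma(x)$ of $x$. The other end of its first witness ends on the side $\sigma(x)$. This holds by definition if that edge is cut at $\alpha(x)$, and by the preceding paragraph if it is cut later.

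(v) Let $d=d(x)$. An internal vertex is activated at a level at most $d+1$. After its activation, or after a toss, $x$ visits at most one node of level less than $d$, and at most one node of each of the levels $d+2,d+1,d$, up to and including its next toss.
\end{proof}

For an edge $e=xy$, let $\beta(e)$ be whichever of $\alpha(x),\alpha(y)$ is farther from the root. By (i), both $x$ and $y$ visit $\beta(e)$. An internal end of $e$ is activated there, so this node is relevant to both ends. By (ii), the parent edge and the first witness of $x$ satisfy
\begin{align}\label{early}
\beta(e)\in\{\alpha(x),\alpha(x)0\}.
\end{align}

\begin{define}
The \emph{label} of an edge $e$ consists of the node $\beta(e)$, together with the following data for its earlier end and for its later end: the depth, the sign, the successor of $\beta(e)$ to which it is sent, and whether it was activated at $\beta(e)$, at the predecessor of $\beta(e)$, or before that.

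The \emph{type} of a vertex consists of its depth, its sign, its activation node, its path in the tree, and the label and direction of each leg. A \emph{history} $h$ is the list of the types of all vertices in a finite run of the procedure on some reduced graph of order $v$. We write $k_c$ for the number of edges with label $c$, so that $\sum_ck_c=2v+1$.
\end{define}

A history determines all the tosses and their outcomes. Set $p(h)=2^{-q}$, where $q$ is the total number of tosses. By (iii), for every reduced graph $H$,
\begin{align}\label{unity}
\sum_{h\text{ a history of }H}p(h)=1 .
\end{align}
We say that a graph $H'$ is \emph{compatible} with $h$ if it joins each outgoing leg to an incoming leg with the same label at a later vertex. Here the labels, the directions and the order are those recorded in $h$.

\begin{lemma}\label{rectangle}
A graph $H'$ is compatible with a history $h$ if and only if $H'$ is reduced and $h$ is a history of $H'$.
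\end{lemma}

\begin{proof}
One implication is immediate. For the other, let $h$ be a history of $H$, and let $H'$ be compatible with $h$. Then $H'$ has no loops. By Lemma \ref{procedure}(iv), each internal vertex is joined in $H'$ to a terminal by an increasing path, and also by a decreasing path. Deleting another vertex leaves one of these paths intact. So $H'$ is reduced.

Suppose that a leg of $x$ leads to $y$ in $H$ and to $y'$ in $H'$, and let $\beta$ be the node of its label. According to $h$, the vertices $y$ and $y'$ have the same depth and sign. It follows that the recorded depths are the depths in $H'$, and that the parent legs are unchanged. Moreover, $y$ and $y'$ both visit $\beta$ and leave it in the same direction, so their recorded motions agree up to and including $\alpha(x)$. If $y$ is deeper than $x$, then by Lemma \ref{procedure}(ii) it is activated at $\beta$ or at its predecessor. In this case the label gives $\alpha(y')=\alpha(y)$.

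The rules for $x$ use no other information about its neighbors, and use none after $\alpha(x)$. Hence the motions and activations recorded in $h$ obey the rules on $H'$. They are therefore the run on $H'$ with the recorded tosses. By compatibility, this run also has the recorded labels and directions.
\end{proof}

It remains to count histories. Their \emph{skeleton} $S$ consists of the following data, in which the names of the vertices do not appear:
\begin{itemize}
\item the finite tree of visited nodes;
\item at each node, the set of pairs (depth, sign) of the vertices arriving live;
\item at each node, the multiset of triples (depth, sign, successor) of the vertices activated there;
\item the numbers $k_c$.
\end{itemize}
A node which is not a leaf of $S$ is \emph{quiet} if it has only one successor in $S$ and no vertex is activated there. Otherwise it is \emph{busy}. There are at most $2v+2$ busy nodes. Define $\omega(S)$ as a product over the quiet nodes at which a toss occurs. Such a node contributes $2^{-3/2}$ if all its live vertices toss, and $2^{-3/4}$ otherwise.

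\begin{lemma}\label{skeletons}
The sum of $\omega(S)$ over all skeletons of order $v$ is at most $K^v$.
\end{lemma}

\begin{proof}
We describe $S$ starting from the root. At a busy node $\nu$, we record the following.
\begin{enumerate}
\item[(a)] For each sign, which outcomes occur among the tosses at $\nu$.
\item[(b)] The triples of the vertices activated at $\nu$.
\item[(c)] The labels of the edges with $\beta(e)=\nu$.
\item[(d)] Which successors of $\nu$ are leaves.
\end{enumerate}
Together with the set of pairs arriving at $\nu$, these data determine the successors of $\nu$ in $S$ and their sets of pairs.

We claim that all these records can be written in a single string of $O(v)$ bits. Items (a) and (d) take $O(1)$ bits per busy node. For (b), suppose $x$ is activated at $\nu$ and $d(x)\geq\ell(\nu)+3$. Then $\nu=\nu'0$, and the parent of $x$ has depth greater than $\ell(\nu')$. This parent was sent to $\nu'0$, so it did not arrive live at $\nu'$. Hence it is activated at $\nu'$ or at $\nu$. Thus, away from the root, every depth in (b) either lies in $[\ell(\nu)-1,\ell(\nu)+2]$, or exceeds by one a depth activated at $\nu$ or at its predecessor. We run through these candidate depths in increasing order, and write the number of vertices activated at each in unary. Each activated vertex creates at most four candidates, so the total length is $O(v)$. Signs and successors take $O(1)$ bits per vertex. For (c), attach each edge to an end activated at $\nu$. Its label then takes $O(1)$ bits. This proves the claim.

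The rest of $S$ consists of at most $2v+2$ chains. A chain starts at a successor of a busy node, passes through quiet nodes, and ends at the next busy node. The set of live pairs is constant along it. At a quiet node, this set determines the successor unless all live vertices toss, in which case there are at most two choices. So the weighted number of choices at a quiet tossing node is at most $2^{-1/2}$.

A chain can end only at its first node, at a tossing node, or immediately after a tossing node. Indeed, suppose that $\nu$ follows a quiet node $\nu'$ and that no toss occurs at either. Then all live vertices at $\nu$ have depth less than $\ell(\nu)$. So every vertex is sent to $\nu0$, and no edge is cut. A deepest vertex activated at $\nu$ would have a deeper neighbor activated earlier, hence at $\nu'$ by Lemma \ref{procedure}(ii). This is impossible, so $\nu$ is quiet.

Consequently, whatever its initial data, the weighted number of choices for a chain is at most $2\sum_{j\geq0}2^{-j/2}<7$. Summing over the chains for each bit string, and then over the strings, proves the lemma.
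\end{proof}

\section{An Inequality for Sums over Graphs}\label{sums}

We now combine the two preceding sections to obtain the main estimate of the paper.

Let $\psi_1,\dots,\psi_N$ generate an exterior algebra, and let $C$ be an antisymmetric complex matrix. The Gaussian functional $\IE$ with covariance $C$ vanishes in odd degrees, and sends $\psi_{i_1}\cdots\psi_{i_{2r}}$ to the Pfaffian of $(C_{i_pi_q})_{p,q}$. Let $J$ be an alternating $4$-tensor, and set $J(\psi)=\sum J_{ijpq}\psi_i\psi_j\psi_p\psi_q$. Expanding Pfaffians as signed sums over matchings gives
\[
\IE\big(\psi_i\psi_jJ(\psi)^v\big)=\sum_HA(H)_{ij},
\]
where $H$ runs over the graphs of order $v$. Define the matrix
\[
F_v(J,C)=\frac1{v!}\sum_{H\text{ reduced}}A(H).
\]
It is homogeneous of degree $2v+1$ in $C$. We have $F_0=C$ and $F_1=0$.

\begin{theorem}\label{graphs}
There is an absolute constant $K_0\geq1$ such that, for $\|C\|\leq1$ and $v\geq2$,
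\[
\|F_v(J,C)\|\leq K_0^v\|J\|^v,\qquad \|F_v(J,C)\|_1\leq K_0^v\|J\|^{v-2}\|J\|_2^2 .
\]
\end{theorem}

\begin{proof}
For a vector $f$, put $\gamma(f)=\|J(Cf,\cdot,\cdot,\cdot)\|_2$. We will show that, as a bilinear form,
\begin{align}\label{bilinear}
|F_v(f,g)|\leq K^v\|J\|^{v-2}\gamma(f)\gamma(g).
\end{align}
The first inequality follows because $\gamma(f)\leq\|J\|$ for unit $f$. The second follows from the singular value decomposition, because $\sum_i\gamma(f_i)^2\leq\|J\|_2^2$ for every orthonormal basis.

By \eqref{unity} and Lemma \ref{rectangle},
\begin{align}\label{regroup}
v!\,F_v=\sum_hp(h)A(h),\qquad A(h):=\sum_{H\text{ compatible with }h}A(H).
\end{align}

\emph{Step 1: a single history.} Take one copy of $\IC^N$ for each label occurring in $h$. Assign to each leg the field of Section \ref{operators} with its label and direction. To an internal vertex $x$ assign the operator $W_x=\sum J_{ijpq}:\!\phi_i\phi_j\phi_p\phi_q\!:$ formed from the fields of its four legs. To the terminals assign $\sum f_i\phi_i$ and $\sum g_i\phi_i$. Let $x_1<\dots<x_{v+2}$ be the order recorded in $h$. An incoming field $\phi_i$ and an outgoing field $\phi_j$ have anticommutator $C_{ij}$ if their labels agree, and all other anticommutators vanish. Moving the incoming fields to the right therefore produces exactly the compatible matchings, with their Pfaffian signs. That is,
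\[
A(h)(f,g)=\pm\langle W_{x_{v+2}}\cdots W_{x_1}1,\,1\rangle ,
\]
where the sign depends only on the order of $s$ and $t$. Exactly $k_c$ outgoing fields have label $c$, so we may insert $\Pi$ between the factors.

Call a leg of an internal vertex \emph{spare} if the other three legs include both directions. By Lemma \ref{procedure}(iv), at most one leg is not spare, and such a leg is the parent leg or the first witness. Let $c_1$ be the label of the first spare leg whose node is farthest from the root among the spare legs. Let $c_2,c_3,c_4$ be the other labels, in order. For a vertex of type $\theta$, set
\[
N(\theta)=\sum_{r=2}^4\sqrt{k_{c_1}k_{c_r}}\geq1 .
\]
Corollary \ref{vertex} gives $\|\Pi W_x\Pi\|\leq6\|J\|N(\theta_x)$.

The vertices $x_1$ and $x_{v+2}$ are the terminals, say $x_1=s$. The vertex $x_2$ has exactly one incoming leg. Hence $W_{x_2}W_{x_1}1$ is a $3$-form of norm at most $\sqrt6\,\gamma(f)$. The same argument applies to the adjoints of the last two factors. Since $v\geq2$, we conclude that
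\begin{align}\label{onehistory}
|A(h)(f,g)|\leq6^v\|J\|^{v-2}\gamma(f)\gamma(g)\prod_{x=1}^vN(\theta_x).
\end{align}

\emph{Step 2: a single skeleton.} Fix $S$, and consider the types which occur in histories with skeleton $S$. Give such a type the weight $w(\theta)$ obtained by multiplying $\frac12$ for each of its tosses at a busy node, and $2^{-1/4}$ for each of its tosses at a quiet node. By Lemma \ref{procedure}(iii), at least two tosses occur at any node where all live vertices toss. Therefore
\begin{align}\label{weights}
p(h)\leq\omega(S)\prod_xw(\theta_x),
\end{align}
where the product includes the terminals. A quiet node has only one successor in $S$. So, for a live vertex of given depth and sign, the possible continuations of its path from any given node have total weight at most one. In particular, the types of a terminal have total weight at most $2(2v+1)$.

Let $\Theta_j$ be the set of internal types which make exactly $j$ tosses before reaching the node of $c_1$. By \eqref{early} and the choice of $c_1$, such a type reaches the nodes of all four labels having made at most $j$ tosses. We claim that for every label $c$, and for $r=2,3,4$,
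\begin{align}\label{schur}
\sum_{\theta\in\Theta_j,\;c_1=c}w(\theta)\leq K(j+1)^42^{-j/4},\qquad
\sum_{\theta\in\Theta_j,\;c_r=c}w(\theta)\leq K(j+1)^4 .
\end{align}
Indeed, $c$ leaves at most two choices for the depth and sign, and it fixes the path up to its node. This part of the path has weight at most $2^{-j/4}$ in the first sum, and at most one in the second. The activation node is a relevant node on it. Applying Lemma \ref{procedure}(v) to the earliest activation node that occurs, we see that there are at most $5(j+1)$ choices for it. The continuations of the path have total weight at most one. Given the path and the activation node, each of the other three labels has at most $5(j+1)$ choices for its node. There are boundedly many choices for all remaining data. This proves \eqref{schur}.

The Cauchy--Schwarz inequality and $\sum_ck_c=2v+1$ now give
\begin{align*}
\sum_\theta w(\theta)N(\theta)
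&\leq\sum_{j\geq0}\sum_{r=2}^4\Big(\sum_{\Theta_j}w\,k_{c_1}\Big)^{1/2}\Big(\sum_{\Theta_j}w\,k_{c_r}\Big)^{1/2}\\
&\leq K(2v+1)\sum_{j\geq0}(j+1)^42^{-j/8}\leq Kv .
\end{align*}
A history is a list of types. Hence, by \eqref{weights},
\[
\sum_{h\text{ with skeleton }S}p(h)\prod_{x=1}^vN(\theta_x)\leq\omega(S)(Kv)^{v+2}.
\]
Sum this over $S$ using Lemma \ref{skeletons}, and insert the result into \eqref{regroup} and \eqref{onehistory}. Since $v^{v+2}/v!\leq K^v$, we obtain \eqref{bilinear}.
\end{proof}

\section{From Graph Inequalities to Zero-Free Disks}\label{disks}

In this section, we restore the tadpoles by means of the usual Hartree--Fock resummation. For a matrix $X$, define the antisymmetric matrix $J[X]_{ij}=12\sum_{p,q}J_{ijpq}X_{pq}$. Then
\begin{align}\label{JX}
\|J[X]\|_2\leq12\|J\|\,\|X\|_2,\qquad\|J[X]\|\leq12\sqrt N\,|J|\,\|X\|_2,
\end{align}
and $\tr(J[X]Y)=\tr(J[Y]X)$. Set
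\[
Z(z)=\IE\,e^{zJ(\psi)},\qquad G(z)_{ij}=Z(z)^{-1}\IE\big(\psi_i\psi_je^{zJ(\psi)}\big).
\]
For an antisymmetric matrix $B$, write $C_B=C(1-BC)^{-1}$. This matrix is antisymmetric, and $C_B=C+CBC_B$.

\begin{lemma}\label{resum}
As formal power series in $z$,
\[
G=\sum_{v\geq0}z^vF_v(J,C_B),\qquad B=zJ[G].
\]
\end{lemma}

\begin{proof}
Division by $Z$ removes the components without terminals. So $G$ is the sum of $z^vA(H)/v!$ over connected graphs. In a connected graph, a tadpole occupies an even number of legs of its base vertex, and hence exactly two. Two tadpoles, taken together with their base vertices, are either nested or disjoint. Delete the maximal tadpoles and suppress their base vertices. The result is a reduced graph. Conversely, each connected graph is obtained in exactly one way from a reduced graph by inserting vertices along its edges, and joining two legs of each new vertex through an arbitrary connected graph with two terminals.

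Vertices and matched pairs are even elements, so these insertions introduce no further signs. There are six choices of the two legs. Hence a new vertex, summed over its tadpoles, acts as the quadratic vertex
\[
6z\sum J_{ijpq}G_{pq}\psi_i\psi_j=\tfrac12\sum B_{ij}\psi_i\psi_j .
\]
Inserting $r$ such vertices on an edge replaces $C$ by $C(BC)^r$. The choices of names for the vertices are accounted for by the factorials, and summing over $r$ gives $C_B$.
\end{proof}

\begin{theorem}\label{zerofree}
There is an absolute constant $c_1>0$ with the following property. Let $C$ be antisymmetric and unitary, and assume
\[
\|J[C]\|\leq c_1,\qquad(1+N|J|)\,\|J\|\leq c_1 .
\]
Then $Z$ has no zeros in the disk $|z|<1$. On this disk $|\log Z|\leq K\Delta$, where $\log Z(0)=0$ and
\[
\Delta=\|J\|_2^2+\|J[C]\|_2^2+|\tr(J[C]C)| .
\]
\end{theorem}

\begin{proof}
Put $\eta=\|J\|$, and let $\mathcal D$ be the set of antisymmetric matrices $B$ with $\|B\|\leq\frac12$ and $\|B\|_2\leq36\eta\sqrt N$. For $B\in\mathcal D$ we have $\|C_B\|\leq2$. If $c_1$ is small, Theorem \ref{graphs} shows that the series
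\[
\Phi(z,B)=\sum_{v\geq0}z^vF_v(J,C_B)=C+CBC_B+Y
\]
converges uniformly for $|z|<1$ and $B\in\mathcal D$. Here $Y$ is the sum of the terms with $v\geq2$, and
\begin{align}\label{Y}
\|Y\|\leq\eta\leq1,\qquad\|Y\|_2^2\leq\|Y\|_1\leq K\|J\|_2^2 .
\end{align}
Thus $\|\Phi\|\leq3$ and $\|\Phi-C\|_2\leq73\eta\sqrt N$. By \eqref{JX},
\[
\|J[\Phi]\|_2\leq36\eta\sqrt N,\qquad\|J[\Phi]\|\leq\|J[C]\|+876N|J|\eta\leq\tfrac12 .
\]
Hence the iteration $B_0=0$, $B_{j+1}(z)=zJ[\Phi(z,B_j(z))]$ produces holomorphic maps from the unit disk to $\mathcal D$. By Lemma \ref{resum}, $B_j$ agrees with $zJ[G]$ through order $j$. Being uniformly bounded, the $B_j$ converge locally uniformly to a holomorphic map $B$ into $\mathcal D$. It follows that $G=\Phi(z,B)$ is holomorphic on the disk, and that $B=zJ[G]$.

Let $\partial_j$ be the left derivative with respect to $\psi_j$. Expanding a Pfaffian along its first row gives $\IE(\psi_iU)=\sum_jC_{ij}\IE(\partial_jU)$. Taking $U=\psi_pe^{zJ(\psi)}$ and contracting with $C^{-1}$, we find
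\begin{align}\label{logder}
-4z\,Z'/Z=\tr\big(C^{-1}(G-C)\big).
\end{align}
The right side has no poles, so $Z$ has no zeros in the disk.

For the last assertion, note that
\[
\|G-C\|_2\leq2\|B\|_2+\|Y\|_2,\qquad\|B\|_2\leq\|J[C]\|_2+12\eta\|G-C\|_2 .
\]
Since $\eta$ is small, \eqref{Y} gives $\|B\|_2^2+\|G-C\|_2^2\leq K\Delta$. The right side of \eqref{logder} equals
\[
z\tr(J[C]C)+z\tr\big(J[C](G-C)\big)+\tr(BCBC_B)+\tr(C^{-1}Y).
\]
Each of these terms has modulus at most $K\Delta$. By the Schwarz lemma $|Z'/Z|\leq K\Delta$, and integration completes the proof.
\end{proof}

\section{Inequalities for the Gauss--Bonnet Integrand}\label{integrand}

Let $n=2m$, and let $R$ be an algebraic curvature tensor on $\IR^n$, with $\sec_R(e_i,e_j)=R_{ijij}$. In the exterior algebra on $N=2n$ generators $\xi_1,\bar\xi_1,\dots,\xi_n,\bar\xi_n$, set
\[
\Omega=\sum_i\xi_i\bar\xi_i,\qquad\widehat R=-\frac12\sum R_{ijpq}\xi_i\xi_j\bar\xi_p\bar\xi_q .
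\]
Then $\widehat I=\Omega^2$. Define $\Pf(R)$ by $\widehat R^{\,m}=\Pf(R)\,\Omega^n$. This is the Gauss--Bonnet integrand, normalized so that $\Pf(I)=1$. For a closed manifold, the Chern--Gauss--Bonnet theorem reads
\begin{align}\label{CGB}
\chi(M)=\frac2{\Vol(S^n)}\int_M\Pf(R)\,dv .
\end{align}

Let $\IE(U)$ be the coefficient of $\Omega^n/n!$ in $Ue^\Omega$. This is a Gaussian functional with $\IE(\xi_i\bar\xi_j)=\delta_{ij}$, and its covariance $C$ is unitary. For a curvature tensor $E$, let $J_E$ be the alternating tensor with $J_E(\xi,\bar\xi)=\widehat E$. It is the antisymmetrization of $-\frac12E$, extended by zero. So each of the three norms of $J_E$ is at most the same norm of $E$. Contracting one pair of generators in $\widehat E$ gives $2\sum(\Ric_E)_{ip}\xi_i\bar\xi_p$. Hence
\begin{align}\label{ricci}
\|J_E[C]\|=2\|\Ric_E\|,\quad\|J_E[C]\|_2^2=8\|\Ric_E\|_2^2,\quad|\tr(J_E[C]C)|=4|\tr\Ric_E| .
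\end{align}
The polarization formula which recovers a curvature tensor from its sectional curvatures does not involve $n$. Splitting complex vectors into real and imaginary parts, we get
\begin{align}\label{polar}
|E|\leq K\max|\sec_E| .
\end{align}

Theorem \ref{zerofree} concerns $e^{\Omega+z\widehat E}$, whereas we need $(\Omega^2+z\widehat E)^m$. For a power series $Z=\sum Z_jz^j$, define
\[
\mathcal LZ(z)=\sum_{j=0}^m\lambda_jZ_jz^j,\qquad\lambda_j=\frac{m!\,(n-2j)!}{n!\,(m-j)!}.
\]
If $\widehat E^j\Omega^{n-2j}=u_j\Omega^n$, then the $j$-th coefficient of $\IE\,e^{z\widehat E}$ is $n!\,u_j/(j!\,(n-2j)!)$, and that of $\Pf(I+zE)$ is $\binom mju_j$. Therefore
\begin{align}\label{LZ}
\mathcal L\big(\IE\,e^{z\widehat E}\big)=\Pf(I+zE).
\end{align}

\begin{lemma}\label{transfer}
\begin{enumerate}
\item[(i)] If a polynomial $Z$ of degree at most $m$ has no zeros in $|z|<r$, then $\mathcal LZ$ has no zeros in $|z|<rm/(2e)$.
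\item[(ii)] Let $f$ be holomorphic on the unit disk, with $f(0)=0$ and $|f|\leq D$, where $0<D\leq m$. Then on $|z|\leq m/(4e^3)$, the polynomial $\mathcal L(e^f)$ has no zeros and $|\log\mathcal L(e^f)|\leq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use Szeg\H{o}'s composition theorem \cite[\S16]{Marden}, applied to the reversed polynomials. It states that if $\sum\binom mjp_jz^j$ has no zeros in $|z|<r$, and $\sum\binom mjq_jz^j$ has none in $|z|<r'$, then $\sum\binom mjp_jq_jz^j$ has none in $|z|<rr'$. So it suffices to show that $q(z)=\sum\binom mj\lambda_jz^j$ has no zeros in $|z|<m/(2e)$.

The ratio of consecutive coefficients of $q$ is $(m-j)/\big(4(j+1)(m-j-\frac12)\big)$. Hence $q(4w)={}_1F_1(-m;\frac12-m;w)$. Kummer's transformation gives
\[
e^{-w}q(4w)=1+\sum_{j\geq1}\frac{(\frac12)_j}{j!}\,\frac{(-w)^j}{(\frac12-m)_j},
\]
where $(x)_j=x(x+1)\cdots(x+j-1)$. The number $|(\frac12-m)_j|$ is at least $2^{-j}m!/(m-j)!$ for $j\leq m$, and at least $2^{-j}m!\,(j-m)!\geq4^{-j}j!$ for $j>m$. In both cases it is at least $(m/(4e))^j$. Also $(\frac12)_j/j!\leq\frac12$. For $|w|\leq m/(8e)$, the sum therefore has modulus at most $\frac12$.

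(ii) Let $|\zeta|\leq m/D$. The Taylor coefficients of $e^{\zeta f}$ have modulus at most $e^m$, and $|e^{\zeta f}|\geq e^{-m}$. For $|z|\leq e^{-2}$, the terms of degree greater than $m$ contribute less than $e^{-m}$. So the Taylor polynomial of degree $m$ has no zeros there. By (i), $\mathcal L(e^{\zeta f})$ has no zeros in $|z|<m/(2e^3)$. It has degree at most $m$ and constant term one. Factoring it, we get $|\log\mathcal L(e^{\zeta f})|\leq m\log2$ on the disk of half that radius. This logarithm is holomorphic in $\zeta$ and vanishes at $\zeta=0$. The Schwarz lemma in $\zeta$ gives the claim.
\end{proof}

We can now prove the pointwise form of Theorem \ref{main}.

\begin{theorem}\label{sharp}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $R$ be an algebraic curvature tensor on $\IR^{2m}$ with $a\leq\sec_R\leq b$, where $a\geq\delta_0b>0$. Then
\[
a^m\leq\Pf(R)\leq b^m .
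\]
Equality holds on the left only if $R=aI$, and on the right only if $R=bI$.
\end{theorem}

\begin{proof}
Let $E\neq0$ be a curvature tensor with $0\leq\sec_E\leq1$. Let
\[
u=\frac{\tr\Ric_E}{n(n-1)}\in(0,1]
\]
be its average sectional curvature. We first bound $\|E\|_2$ in terms of $u$.

For a unit vector $x$, the Jacobi operator $E_x=E(x,\cdot,x,\cdot)$ satisfies $0\leq E_x\leq1$. So $\|E_x\|_2^2\leq\Ric_E(x,x)$. Put $T_{ijpq}=E_{ijpq}+E_{pjiq}$. For $i\neq p$, the matrix $T_{i\cdot p\cdot}$ is the difference of the Jacobi operators of $(e_i\pm e_p)/\sqrt2$, and for $i=p$ it is $2E_{e_i}$. In both cases its squared norm is at most $2(\Ric_E)_{ii}+2(\Ric_E)_{pp}$. Hence $\|T\|_2^2\leq4n^3u$. The Bianchi identity gives $3E_{ijpq}=T_{ijpq}-T_{jipq}$. Since also $0\leq\Ric_E\leq n$, we obtain
\begin{align}\label{HS}
\|E\|_2^2\leq2n^3u,\qquad\|\Ric_E\|_2^2\leq n^3u,\qquad\tr\Ric_E\leq n^2u .
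\end{align}

Let $J=(\rho/n)J_E$, with $0<\rho\leq1$. By \eqref{flat}, \eqref{ricci} and \eqref{polar}, each of $\|J[C]\|$, $N|J|$ and $\|J\|$ is at most $K\rho$. By \eqref{ricci} and \eqref{HS}, we have $\Delta\leq K\rho\,mu$. We may thus fix an absolute constant $\rho$ for which Theorem \ref{zerofree} applies and gives $|\log Z|\leq mu$ on the unit disk.

Set $r=\rho/(8e^3)$. By \eqref{LZ} and Lemma \ref{transfer}(ii), the polynomial $P(z)=\Pf(I+zE)$ has no zeros in $|z|\leq r$, and $|\log P|\leq mu$ there. We also have $P'(0)=mu$, since $\widehat E\,\Omega^{n-2}=u\,\Omega^n$. Cauchy's estimates now give
\[
|\log P(z)-muz|\leq\frac{2mu|z|^2}{r^2}\leq\frac{mu|z|}2\qquad\text{for }|z|\leq\frac{r^2}4 .
\]
Consequently,
\begin{align}\label{strict}
0<\Pf(I-zE)<1<\Pf(I+zE)\qquad\text{for }0<z\leq r^2/4 .
\end{align}

Set $\delta_0=(1+r^2/4)^{-1}$. If $R\neq aI$, apply \eqref{strict} with $E=(R-aI)/(b-a)$ and $z=(b-a)/a$. This gives $\Pf(R)>a^m$. If $R\neq bI$, apply it with $E=(bI-R)/(b-a)$ and $z=(b-a)/b$. This gives $\Pf(R)<b^m$.
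\end{proof}

Theorem \ref{main} follows by applying Theorem \ref{sharp} to $-R$ at each point and integrating, using \eqref{CGB}. In the same way, Theorem \ref{main2} follows from the next result.

\begin{theorem}\label{mixed}
There is an absolute constant $c_0>0$ such that $\Pf(I+E)\geq2^{-m}$ for every algebraic curvature tensor $E$ on $\IR^n$, $n=2m$, with
\[
\|\Ric_E\|\leq c_0n,\qquad(1+\max|\sec_E|)\,\|E\|\leq c_0n .
\]
\end{theorem}

\begin{proof}
By \eqref{ricci} and \eqref{polar}, the tensor $J=(8e/n)J_E$ satisfies the hypotheses of Theorem \ref{zerofree} when $c_0$ is small. The corresponding polynomial $Z$ has degree at most $m$. By \eqref{LZ} and Lemma \ref{transfer}(i), $\Pf(I+zE)$ has no zeros in $|z|<2$. This is a real polynomial of degree at most $m$ with constant term one. Its value at $z=1$ is therefore positive, and factoring shows that it is at least $2^{-m}$.
\end{proof}

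\section{Betti Number Growth and $L^2$-Betti Numbers}\label{growth}

We end by combining Theorem \ref{main} with the known upper bounds. Let $M^n$ be closed, with $n\geq4$ and $-(1+\epsilon)^2\leq\sec_g\leq-1$. Suppose that $\epsilon_{n,k}=n-1-2k(1+\epsilon)$ is positive. Then $b_k^{(2)}(M)=0$ by \cite{DX}. Moreover, by \cite[Section 7]{DS},
\begin{align}\label{price}
\frac{b_k(M)}{\Vol(M)}\leq c(n,k)\,e^{-\epsilon_{n,k}\operatorname{inj}(M)}
\end{align}
whenever the injectivity radius exceeds $1+(\log2)/\epsilon_{n,k}$.

\begin{corollary}\label{betti}
Let $n=2m\geq4$, and let $\epsilon\geq0$ satisfy $(1+\epsilon)^2\leq\delta_0^{-1}$. Let $\mathcal K$ be the set of $k\equiv m\pmod2$ with $|k-m|\leq\epsilon m+\frac12$. Every closed oriented $n$-manifold with $-(1+\epsilon)^2\leq\sec_g\leq-1$ satisfies
\[
\sum_{k\in\mathcal K}b_k^{(2)}(M)\geq\frac{2\Vol(M)}{\Vol(S^n)},
\]
with equality if and only if $\sec_g\equiv-1$. If $M_i$ is a sequence of such manifolds with $\operatorname{inj}(M_i)\to\infty$, then
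\[
\liminf_{i\to\infty}\;\sum_{k\in\mathcal K}\frac{b_k(M_i)}{\Vol(M_i)}\geq\frac2{\Vol(S^n)} .
\]
\end{corollary}

\begin{proof}
If $k<m-\epsilon m-\frac12$, then $2k<(n-1)(1-\epsilon)$, and so $\epsilon_{n,k}>0$. By Poincar\'e duality, $b_k^{(2)}(M)=0$ whenever $|k-m|>\epsilon m+\frac12$. Atiyah's formula $\chi(M)=\sum_k(-1)^kb_k^{(2)}(M)$ \cite{Atiyah} and Theorem \ref{main} then give
\[
\sum_{k\in\mathcal K}b_k^{(2)}(M)\geq(-1)^m\chi(M)\geq\frac{2\Vol(M)}{\Vol(S^n)} .
\]
The second inequality is strict unless $\sec_g\equiv-1$. In that case only $b_m^{(2)}$ is nonzero, and both inequalities are equalities. For the sequence $M_i$, use \eqref{price} in place of the vanishing theorem, together with the ordinary Euler--Poincar\'e formula.
\end{proof}

In particular, the universal cover of each of these manifolds carries a nonzero $L^2$-harmonic form. Singer's conjecture predicts that the whole sum in Corollary \ref{betti} comes from $k=m$. Whether this holds under a pinching hypothesis independent of the dimension remains open.

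\begin{thebibliography}{99}

\bibitem{Atiyah} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem{BB} W. Ballmann, J. Br\"uning, \emph{On the spectral theory of manifolds with cusps}, J. Math. Pures Appl. 80 (2001).

\bibitem{Barvinok} A. Barvinok, \emph{Stability and complexity of mixed discriminants}, Math. Comp. 89 (2020).

\bibitem{Bell} J. S. Bell, \emph{On a conjecture of C. N. Yang}, Phys. Lett. 2 (1962).

\bibitem{BK} J.-P. Bourguignon, H. Karcher, \emph{Curvature operators: pinching estimates and geometric examples}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Chern} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955).

\bibitem{Christiansen} M. R. Christiansen, \emph{Hilbert--Schmidt estimates for fermionic 2-body operators}, arXiv:2305.00834.

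\bibitem{CHN} M. R. Christiansen, C. Hainzl, P. T. Nam, \emph{The Gell-Mann--Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime}, arXiv:2208.01581.

\bibitem{DS} L. F. Di Cerbo, M. Stern, \emph{Price inequalities and Betti number growth on manifolds without conjugate points}, arXiv:1704.06354.

\bibitem{DX} H. Donnelly, F. Xavier, \emph{On the differential form spectrum of negatively curved Riemannian manifolds}, Amer. J. Math. 106 (1984).

\bibitem{FJ} F. T. Farrell, L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

\bibitem{FKT} J. Feldman, H. Kn\"orrer, E. Trubowitz, \emph{Convergence of perturbation expansions in fermionic models. Part 1: Nonperturbative bounds}, arXiv:math-ph/0209045.

\bibitem{Geroch} R. Geroch, \emph{Positive sectional curvatures does not imply positive Gauss--Bonnet integrand}, Proc. Amer. Math. Soc. 54 (1976).

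\bibitem{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem{GT} M. Gromov, W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem{HW} T. Huang, W. Wang, \emph{Decomposition of the curvature operator and applications to the Hopf conjecture}, arXiv:2507.15237.

\bibitem{JX} J. Jost, Y. L. Xin, \emph{Vanishing theorems for $L^2$-cohomology groups}, J. Reine Angew. Math. 525 (2000).

\bibitem{LEC} A. Lempel, S. Even, I. Cederbaum, \emph{An algorithm for planarity testing of graphs}, in Theory of Graphs (Rome, 1966), Gordon and Breach, 1967.

\bibitem{Marden} M. Marden, \emph{Geometry of Polynomials}, 2nd ed., Amer. Math. Soc., 1966.

\bibitem{MS} J. A. Mingo, R. Speicher, \emph{Sharp bounds for sums associated to graphs of matrices}, J. Funct. Anal. 262 (2012).

\bibitem{Ontaneda} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. Inst. Hautes \'Etudes Sci. 131 (2020).

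\bibitem{OpenAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint (2026), github.com/openai/math.

\bibitem{SW} M. Salmhofer, C. Wieczerkowski, \emph{Positivity and convergence in fermionic quantum field theory}, arXiv:math-ph/9909002.

\bibitem{Ville} M. Ville, \emph{Sur le volume des vari\'et\'es riemanniennes pinc\'ees}, Bull. Soc. Math. France 115 (1987).

\bibitem{Zlokapa} A. Zlokapa, \emph{A rigorous quasipolynomial-time classical algorithm for SYK thermal expectations}, arXiv:2604.21089.

\end{thebibliography}

\end{document}
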